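\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Y}{\mathbb Y}
\newcommand{\U}{\mathbb U}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Ward equation with arbitrary scattering data]{The Cauchy problem of the Ward equation with arbitrary scattering data}
\author{Claude}
\date{Autonomous unpublished manuscript}
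\maketitle

\section*{Abstract}
We solve the Cauchy problem of the Ward equation in light-cone coordinates for all data in $W^{5,1}(\R^2)$, removing the hypotheses on the poles made in \cite{Wu1}, \cite{Wu2}. The solution is unique and bounded, and it approaches a possibly infinite sum of solitons uniformly in space. We also compute the energy carried neither by the solitons nor by free radiation. It vanishes exactly when a Fredholm determinant of the data has no singular inner factor.

\tableofcontents

\section{Introduction}

In light-cone coordinates the Ward equation, also called the modified $2+1$ chiral model, reads $\partial_x(J^{-1}J_t)=\partial_y(J^{-1}J_y)$, where $J:\R^3\to SU(n)$. It is a reduction of the self-dual Yang--Mills equation in split signature \cite{W88}, \cite{DTU}. Setting $J^{-1}J_y=-Q_x$ and $J^{-1}J_t=-Q_y$, one arrives at
\begin{equation}\label{ward}
Q_{xt}=Q_{yy}+[Q_y,Q_x],\qquad Q:\R^3\to su(n).
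\end{equation}
This is the compatibility condition of the Lax pair
\begin{equation}\label{lax}
\cL\Psi=Q_x\Psi,\quad \cM\Psi=Q_y\Psi,\qquad \cL=\partial_y-\la\partial_x,\quad \cM=\partial_t-\la\partial_y .
\end{equation}
The Cauchy problem prescribes $Q(x,y,0)=Q_0(x,y)$. The plane $t=0$ is characteristic, so domains of dependence are unbounded.

Solitons, including ones with multiple poles and nontrivial scattering, were found by Ward \cite{W88}, \cite{W95} and classified by Dai and Terng \cite{DT}.

For small data, inverse scattering was developed by Villarroel \cite{V}, Fokas and Ioannidou \cite{FI}, and Dai, Terng and Uhlenbeck \cite{DTU}. Wu \cite{Wu1} solved (\ref{ward}) for large data in a class $\mathbb P_{\infty,k,1}\subset W^{k,1}$, $k\ge7$, provided that the eigenfunction of $Q_0$ has no poles. In \cite{Wu2} she allowed finitely many poles, none of them real. We know of no more general result for this problem. As for the AKNS system \cite{Z2}, however, poles can accumulate on the real axis, even for Schwartz data.

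Our aim is to remove every spectral hypothesis and to determine the long-time behavior of all the solutions. Throughout, $Q_0$ is $su(n)$-valued, $u_0=\partial_xQ_0$, $\la=\alpha+i\beta$, and $|A|^2=\tr A^*A$. We call $\|Q_x\|_2^2=\iint|Q_x|^2dxdy$ the energy. For the direct problem we prove:

\begin{theorem}\label{T1}
Let $Q_0\in W^{5,1}(\R^2)$, and let $D(\la)$ be the Fredholm determinant of Definition \ref{Ddet}. Then $D$ is holomorphic in $\C^+$ and continuous up to $\R$, $|D|\le1$, and $D(i\beta)\to1$ as $\beta\to\infty$. Moreover:
\begin{itemize}
\item[(i)] The set $Z=\{\la_j\}$ of zeros of $D$ in $\C^+$ is bounded. For $\la\in\C^+\setminus Z$, the equation $\cL\Psi_0=u_0\Psi_0$ has exactly one solution tending to $1$ as $|x|+|y|\to\infty$. The function $D\Psi_0$ is holomorphic in $\C^+$, each $\la_j$ is a pole of $\Psi_0$, and for some $R$ the function $\Psi_0$ is uniformly bounded for $|\la|\ge R$.
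\item[(ii)] The following trace formula holds:
\begin{equation}\label{trace}
\|u_0\|_2^2=8\pi\sum_jm_j\im\la_j-4\int_\R\log|D(p)|\,dp+4\pi\sigma(\R).
\end{equation}
\end{itemize}
\end{theorem}

\begin{definition}
Here $m_j$ is the order of the zero $\la_j$, and $\sigma$ is the positive singular measure in the canonical factorization of $D$ \cite[Ch.~II]{Ga}:
\begin{equation}\label{canon}
\log|D(\la)|=\sum_jm_j\log\Big|\frac{\la-\la_j}{\la-\bar\la_j}\Big|+\int_\R\frac{\beta}{|p-\la|^2}\Big(\frac{\log|D(p)|}\pi\,dp-d\sigma(p)\Big).
\end{equation}
\end{definition}

We recover the solution without passing through a Riemann--Hilbert problem on the real axis. For fixed $(x,y,t)$ with $t\neq0$, consider
\begin{equation}\label{formula}
\begin{gathered}
\partial_{\bar\la}f=af\ \text{ on }\C,\qquad f(\infty)=1,\qquad a(\la)=t\,u_0(x-t|\la|^2,\,y+2t\alpha),\\
Q(x,y,t)=\frac1\pi\int_\C af\,dA,
\end{gathered}
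\end{equation}
where $dA$ is area measure.

\begin{theorem}\label{T2}
For every $Q_0\in W^{k,1}(\R^2)$, $k\ge5$, the Cauchy problem of (\ref{ward}) has exactly one global solution. It is given by (\ref{formula}), and its energy is constant. The derivatives
\begin{equation}\label{ders}
\partial_x^i\partial_y^jQ\quad(i+j\le k-3),\qquad \partial_x^i\partial_y^j\partial_tQ\quad(i+j\le k-4)
\end{equation}
are continuous on each of the half-spaces $\pm t\ge0$ and bounded for bounded $t$. For $t\ne0$ they tend to $0$ as $|x|+|y|\to\infty$. If $Q_0$ is Schwartz, $Q$ is $C^\infty$ on each half-space. If $\Psi_0$ is bounded on $\R^2\times\C^+$, the derivatives (\ref{ders}) are $O((1+|t|)^{-1/2})$, uniformly in $x,y$.
\end{theorem}

\begin{definition}\label{Dsol}
A \emph{global solution} is a continuous $Q$ which, on each of the half-spaces $\pm t\ge0$, solves (\ref{ward}) and has the following properties: $Q,Q_x,Q_y$ are $C^1$; $Q$ and its first derivatives are bounded for bounded $t$; and $Q,Q_y\to0$ as $|x|+|y|\to\infty$ for each $t$.
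\end{definition}

The hypothesis of \cite{Wu1} makes $\Psi_0$ bounded \cite[Corollary 4.1]{Wu1}, so in that case we obtain the decay rate of the linear equation. For $W^{k,1}$ data we make no claim about higher time derivatives. Already $Q_t$ jumps at $t=0$ in general (Remark \ref{jump}).

Problem (\ref{formula}) is a $2+1$ dimensional analogue of the Sparling equation, which recovers a self-dual field from characteristic data \cite{N}. It is always solvable because of a reality condition. This mechanism is familiar from Zhou's vanishing lemma \cite{Z1}, from Mason's twistor construction \cite{M}, and from \cite{DTU}, \cite{Wu1}.

Our main results describe the solution for large times.

\begin{theorem}\label{T3}
Let $Q_0\in W^{5,1}(\R^2)$. For each $j$ there is a soliton $S_j$ with pole $\la_j$, satisfying $|S_j|\le C_nm_j\im\la_j$ and $\|\partial_xS_j(t)\|_2^2=8\pi m_j\im\la_j$, such that
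\[
\lim_{t\to\pm\infty}\ \sup_{x,y}\Big|Q(x,y,t)-\sum_jS_j(x,y,t)\Big|=0 .
\]
In particular $Q\in L^\infty(\R^3)$. If $Z=\emptyset$ then $\|Q(t)\|_\infty\to0$, and otherwise $\inf_t\|Q(t)\|_\infty>0$.
\end{theorem}

\begin{definition}
Adapting \cite{DT} to our coordinates, a \emph{soliton with pole} $\mu\in\C^+$ is a real-analytic solution $S$ of (\ref{ward}) on $\R^3$, of finite energy and tending to $0$ at spatial infinity, whose Lax pair has a solution $B$ that is rational in $\la$, has poles only at $\mu,\bar\mu$, and satisfies $B(\infty)=1$ and $B(\bar\la)^*B(\la)=1$.
\end{definition}

The series converges uniformly by (\ref{trace}). The convergence in time is uniform up to and across the light cone, where real singularities of $\Psi_0$ could interfere. We control them by a bound for $\log|f|$ which is linear in $|\partial_x^2Q_0|$. It comes from the subharmonicity argument used by Donaldson \cite{Do} for Hermitian metrics.

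Let $U(t)$ be the group of the linear equation $Q_{xt}=Q_{yy}$, that is, the Fourier multiplier $e^{it\eta^2/\xi}$.

\begin{theorem}\label{T4}
Let $Q_0\in W^{5,1}(\R^2)$. As $t\to\pm\infty$, $U(-t)Q_x(t)$ converges weakly in $L^2$ to a function $u_\pm$ with $\|u_\pm\|_2^2=-4\int_\R\log|D|$. For every finite $N\ge0$,
\[
\lim_{t\to\pm\infty}\Big\|Q_x(t)-\sum_{j\le N}\partial_xS_j(t)-U(t)u_\pm\Big\|_2^2=8\pi\sum_{j>N}m_j\im\la_j+4\pi\sigma(\R).
\]
Thus soliton resolution holds in the energy norm, in the sense that this limit tends to $0$ as $N\to\infty$, if and only if $D$ has no singular inner factor.
\end{theorem}

The two ingredients are exact identities for the energy of a soliton and for the energy radiated in each direction. They account for the first two terms of (\ref{trace}), a trace formula in the tradition of \cite{ZF}. Neither infinitely many solitons nor the third term can be excluded, even for Schwartz data. In one space dimension, an explicit formula was likewise used to prove soliton resolution for the Benjamin--Ono equation \cite{GGM}.

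Sections \ref{S2} and \ref{S3} treat the direct problem and prove Theorem \ref{T1}. Section \ref{S4} studies the $\db$-problem, and Section \ref{S5} proves Theorem \ref{T2}. The solitons are constructed in Section \ref{S6}. Theorems \ref{T3} and \ref{T4} are proved in Sections \ref{S7} and \ref{S8}, and we end with examples.

\section{Direct problem I: Eigenfunctions and a Fredholm determinant}\label{S2}

Let $P_\pm$ be the projections of $L^2(dx)$ onto positive and negative frequencies, and let $L^2_\pm$ be their ranges, the Hardy spaces of $\C^\pm$. We write $C_b$ for bounded continuous functions and $C_0$ for those vanishing at infinity. For $m\ge2$, $W^{m,1}(\R^2)$ is an algebra in which $C_c^\infty$ is dense, and
\begin{equation}\label{sob}
\|h\|_\infty+\int\sup_y|h|\,dx+\int\sup_x|h|\,dy+\int\|h(\cdot,y)\|_{H^1}dy\le C\|h\|_{W^{2,1}} .
\end{equation}

Let $\Y=C_b(\R_y;L^2(dx))$. Let $\U$ be the completion of the trace-free matrix functions $u\in C_c^\infty(\R^2)$ in the norm $\int\|u(\cdot,y)\|_{L^\infty\cap H^{1/2}}dy$. For $\beta\ge0$ define $G=G_\la:L^1_yL^2_x\to\Y$ by
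\[
Gh(y)=\int_{-\infty}^ye^{\la(y-y')\partial_x}P_+h(y')\,dy'-\int_y^\infty e^{\la(y-y')\partial_x}P_-h(y')\,dy' .
\]
Its kernel $G(y,y')$ is a contraction of $L^2(dx)$, and $\cL Gh=h$. As in \cite{FI}, \cite{Wu1}, the eigenfunction of $u$ is defined by
\begin{equation}\label{int}
\Psi=1+G(u\Psi),\qquad\Psi-1\in\Y .
\end{equation}
If $u$ is small in $L^1_yH^m_x$, $m\ge1$, the Neumann series solves (\ref{int}) in $1+C_b(\R;H^m)$.

Split multiplication by $u\in\U$ as $u^d+u^o$, where $u^d=P_+uP_++P_-uP_-$. Choose a positive integrable $\rho(y)\ge\|u(\cdot,y)\|_{L^\infty\cap H^{1/2}}$ and put $\mathcal H=L^2(\rho\,dy;L^2(dx;\C^n))$. The operator $Gu^d$ is the direct sum of a forward and a backward Volterra operator. So the kernel of its $l$-th power is bounded by $\rho(y')\|\rho\|_1^{l-1}/(l-1)!$, and $(1-Gu^d)^{-1}$ is bounded on $\mathcal H$. The operator $u^o(y)$ consists of two Hankel operators, and its Hilbert--Schmidt norm is at most $C\|u(\cdot,y)\|_{H^{1/2}}$. Hence $Gu^o$ is Hilbert--Schmidt on $\mathcal H$. All these bounds depend only on $\|\rho\|_1$.

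\begin{definition}\label{Ddet}
Put $T=(1-Gu^d)^{-1}Gu^o$ and $\cD(u,\la)=\det_2(1-T)$. The Fredholm determinant of $Q_0$ is $D(\la)=\cD(u_0,\la)$.
\end{definition}

The traces of $T^l$, $l\ge2$, are integrals of kernels, so $\cD$ does not depend on $\rho$.

\begin{lemma}\label{Ldet}
\emph{(i)} $\cD$ is continuous on $\U\times\overline{\C^+}$, and holomorphic in $u$ and in $\la\in\C^+$. On bounded subsets of $\U$ it is bounded and Lipschitz in $u$, uniformly in $\la$. Also $\cD(u,i\beta)\to1$ as $\beta\to\infty$.

\emph{(ii)} $\cD(u,\la)=0$ if and only if $\psi=G(u\psi)$ has a nonzero solution in $\Y$. Where $\cD\ne0$, equation (\ref{int}) has a unique solution $\Psi[u,\la]$, and $\iint u(\Psi-1)$ is continuous in $(u,\la)$. The $\Y$-valued function $\cD\cdot(\Psi-1)$ extends holomorphically in $u$ and in $\la\in\C^+$.

\emph{(iii)} For $p,b\in\R$ and $c>0$,
\begin{gather*}
\cD(u(x-py,y),\la)=\cD(u,\la+p),\qquad \cD(u(cx+b,y),0)=\cD(u,0),\\
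\cD(-u(-x,-y),\la)=\cD(u,\la).
\end{gather*}
\end{lemma}

\begin{proof}
By Carleman's inequalities \cite[XI.6]{DS}, $|\det_2(1-T)|$ and $\|\det_2(1-T)(1-T)^{-1}\|$ are at most $\exp\frac12(1+\|T\|_{HS}^2)$. The operator $T$ is holomorphic in $\la\in\C^+$ and along complex lines in $\U$, and Cauchy's estimate gives the Lipschitz bound. Since $1-Gu=(1-Gu^d)(1-T)$ and $Gu$ maps $\mathcal H$ into $\Y\subset\mathcal H$, the solvability and holomorphy statements in (ii) follow.

Let $(u_l,\la_l)\to(u,\la)$. Along a subsequence, $u_l(\cdot,y)$ converges for almost every $y$, with a common majorant $\rho$. The kernels $G_{\la_l}(y,y')$ converge strongly. By dominated convergence, $Gu_l^d$ converges strongly, $Gu_l^o$ converges in Hilbert--Schmidt norm, and the function $Gu_l$ converges in $\mathcal H$. This proves the continuity statements. In the same way $\|T\|_{HS}\to0$ for $\la=i\beta\to i\infty$, since the kernel of $G$ tends strongly to $0$. Finally, each change of variables in (iii) conjugates the operators $T$.
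\end{proof}

For $\la\in\C^+$, $\cL$ is a multiple of the Cauchy--Riemann operator in $z=x+\la y$, and $G$ is convolution with $-1/(2\pi iz)$. We record four consequences.
\begin{itemize}
\item[(a)] If $\psi\in\Y$ and $\cL\psi=h\in L_y^1L_x^2$, then $\psi=Gh$.
\item[(b)] $G$ maps $L^{4/3}$ to $L^4$ and $L^1\cap L^4$ to $C_0$. If $u\in\U\cap L^1\cap L^\infty$, then $u\Y\subset L^1\cap L^2$. Using the equation twice, we see that $\Psi-1$, and every $\psi$ in Lemma \ref{Ldet}(ii), lies in $L^4\cap C_0$. Likewise $\cD\cdot(\Psi-1)$ is holomorphic with values in $C_0$.
\item[(c)] If $\cL\Psi=u\Psi$ and $\Psi\to1$ at infinity, then $\det\Psi=1$, and every solution $\psi$ tending to $0$ vanishes. Indeed $\det\Psi$ and $\Psi^{-1}\psi$ are entire in $z$.
\item[(d)] If $\phi$ is bounded and $\cL\phi\in L^2$, then $\nabla\phi\in L^2$ and $\phi_x=\cA_\la\cL\phi$, where $\cA_\la=\partial_xG$ is the Calder\'on--Zygmund multiplier $\xi/(\eta-\la\xi)$. Indeed the difference of the two sides is a polynomial, and it is also the sum of an $L^2$ function and a derivative of a bounded function.
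\end{itemize}

\begin{proof}[Proof of Theorem \ref{T1}(i)]
For large $|\la|$, the substitution $\Psi_0=(1-Q_0/\la)\Phi$ gives
\[
\cL\Phi=\la^{-1}(1-Q_0/\la)^{-1}(\partial_yQ_0-u_0Q_0)\,\Phi .
\]
The new potential is $O(1/|\la|)$ in $L^1_yH^1_x\cap L^1\cap L^\infty$. So for $|\la|\ge R$ we obtain a solution $\Psi_0=1+O(1/|\la|)$ tending to $1$ at infinity. By (b) and (c), $D(\la)\ne0$ there and $\Psi_0=\Psi[u_0,\la]$. If $\Psi_0$ were regular at a zero of $D$, then (c) would contradict Lemma \ref{Ldet}(ii). The other assertions are contained in (b) and (c).
\end{proof}

Put $\omega=\Psi_x\Psi^{-1}$. Differentiating $\cL\Psi=u\Psi$ gives
\begin{equation}\label{om}
\cL\omega=u_x+[u,\omega],\qquad \cL\tr\omega^2=2\tr(\omega u_x).
\end{equation}
The next lemma is an analogue of Widom's formula for block Toeplitz determinants \cite{Wi}, \cite{CGL}.

\begin{lemma}\label{Lvar}
Let $u,\dot u\in C_c^\infty$ be trace-free, with $u$ small in $L^1_yH^1_x$, and let $\beta\ge0$. Then
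\[
\frac d{d\epsilon}\Big|_{\epsilon=0}\log\cD(u+\epsilon\dot u,\la)=\frac1{2\pi i}\iint\tr(\omega\dot u)\,dxdy .
\]
\end{lemma}

\begin{proof}
By continuity we may assume $\beta>0$. Put $\cR=(1-Gu)^{-1}G$ and $\cR^d=(1-Gu^d)^{-1}G$, and let $E=\cR-\cR^d=\cR u^o\cR^d=\cR^du^o\cR$. We have $(1-T)^{-1}T=\cR u^o$ and $\dot T=\cR^d\dot u^o+\cR^d\dot u^d\cR^du^o$. So the derivative is
\[
-\Tr\big((1-T)^{-1}T\dot T\big)=-\Tr(E\dot u^o)-\Tr\big((E-\cR^du^o\cR^d)\dot u^d\big).
\]
Both terms are traces of products of two Hilbert--Schmidt operators, and can be computed by integrating the kernels over $y=y'$. Since $u$ is smooth, $u^o(y)$ is of trace class. Hence the kernels of $E$ and $\cR^du^o\cR^d$ take trace-class values, and they are continuous across the diagonal. The operator $\cR^du^o\cR^d\dot u^d$ exchanges $L^2_+$ and $L^2_-$ and contributes nothing. The derivative therefore equals $-\int\Tr(E(y,y)\dot u(y))\,dy$.

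By (a), $\cR=\Psi G\Psi^{-1}$. Also $\cR^d(y+0,y)=P_+$. So $E(y,y)=\Psi P_+\Psi^{-1}-P_+$, and this operator has the continuous kernel $\frac i{2\pi}(\Psi(x,y)\Psi(x',y)^{-1}-1)/(x-x')$. Its value at $x'=x$ is $\frac i{2\pi}\omega$.
\end{proof}

\begin{lemma}\label{Lkappa}
For $Q_0\in W^{5,1}$ and $\la\in\C^+\setminus Z$,
\[
4\pi i\,\frac{D'(\la)}{D(\la)}=\kappa(\la),\qquad\text{where }\ \kappa(\la)=\iint\tr(\partial_x\Psi_0\,\Psi_0^{-1})^2dxdy .
\]
\end{lemma}

\begin{proof}
First take a small $u\in C_c^\infty$. Then $\Psi$ is holomorphic in $z$ near infinity, so $\omega=O(|z|^{-2})$. Lemmas \ref{Ldet}(iii) and \ref{Lvar} and (\ref{om}) give
\[
4\pi i\,\partial_\la\log\cD=-2\iint y\tr(\omega u_x)=-\iint y\,\cL\tr\omega^2=\iint\tr\omega^2 .
\]
By (b) and (d), the two ends are holomorphic functions of $u\in W^{2,1}$ where $\cD\ne0$. The identity extends to all $u\in C_c^\infty$ by analytic continuation along the line $\C u$, and then to $u_0$ by density.
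\end{proof}

\section{Direct problem II: The radiation field and the trace formula}\label{S3}

For $X,p\in\R$ and $0<t\le\infty$, consider the potential
\begin{equation}\label{v}
v_{X,p,t}(s,y)=u_0\big(X-py-y^2/4t-s^2,\ y\big),
\end{equation}
in which $s$ plays the role of $x$. We claim that
\begin{equation}\label{vb}
\|v_{X,p,t}\|_{\U\cap L^1}\le C\|u_0\|_{W^{2,1}} .
\end{equation}
It suffices to bound $h(-s^2)$ in $L^1\cap L^\infty\cap H^{1/2}$ by $\|h\|_{W^{2,1}(\R)}$. Write $h=\sum h_l$ with $h_l$ supported in $[l-1,l+1]$ and $\sum\|h_l\|_{C^1}\le C\|h\|_{W^{2,1}}$. The support of $g_l(s)=h_l(-s^2)$ has measure at most $C(1+|l|)^{-1/2}$, and $|g_l'|\le C(1+|l|)^{1/2}\|h_l\|_{C^1}$. So $\|g_l\|_{\dot H^{1/2}}^2\le\|g_l\|_2\|g_l'\|_2\le C\|h_l\|_{C^1}^2$, and the other norms are bounded trivially. This proves (\ref{vb}).

By density, $v_{X,p,t}\in\U\cap L^1$ is continuous in $(X,p,t)$. It is $C^1$ in $X$, because $\partial_xu_0\in W^{2,1}$. With $v=v_{X,p,\infty}$, define
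\[
\tau(X,p)=\cD(v,0),\qquad F(X,p)=\frac1{2\pi}\iint v\,\Psi[v,0]\,dsdy .
\]
We shall see in Section \ref{S8} that $F$ is the radiation field of $Q$.

\begin{lemma}\label{Lrad}
The function $\tau$ has no zeros, so $F$ is well defined. It takes values in $su(n)$, and
\[
\tau_X=-|F_X|^2\tau,\qquad\tau(-\infty,p)=1,\qquad\tau(+\infty,p)=|D(p)|^2 .
\]
Consequently
\begin{equation}\label{rad}
\int_\R|F_X(X,p)|^2dX=-2\log|D(p)| .
\end{equation}
\end{lemma}

\begin{proof}
Replacing $u_0$ by $u_0(x-py,y)$, we may assume $p=0$. All eigenfunctions in this proof are taken at $\la=0$.

\emph{Step 1: no zeros.} Suppose $\psi=G(v\psi)$ with $\psi\in\Y$. Then $\psi_y=v\psi$, and the limits $\psi_\pm$ at $y=\pm\infty$ lie in $L^2_\pm$. Since $v$ is skew-Hermitian and even in $s$, the function $\psi(-s,y)^*\psi(s,y)$ is independent of $y$. It is therefore the boundary value of both functions $\psi_\pm(-\bar z)^*\psi_\pm(z)$, which belong to the integrable Hardy classes of $\C^\pm$. So it vanishes. Taking $z$ imaginary gives $\psi_+=0$, and hence $\psi=0$.

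\emph{Step 2: a reflection.} Let $u\in C_c^\infty$ be small and $su(n)$-valued. Its eigenfunction is characterized by $\Psi_y=u\Psi$ and $\Psi-1\in L^2_\pm$ for large $\pm y$. It follows that $\det\Psi=1$, and that $(\Psi(-x,y)^*)^{-1}$ is the eigenfunction of $u(-x,y)$. The corresponding function $\omega$ is $\omega(-x,y)^*$. Integrating Lemma \ref{Lvar} along $\epsilon u$, $0\le\epsilon\le1$, we get
\begin{equation}\label{refl}
\cD(u(-x,y),0)=\overline{\cD(u,0)} .
\end{equation}

\emph{Step 3: the differential equation.} Fix $X$. Assume first that $u_0\in C_c^\infty$ and that $v$ is small in $L^1_yH^2_s$, and write $\Psi=\Psi[v,0]$. By (\ref{int}), $\Psi=1+iF/s+O(s^{-2})$. Step 2 gives $\det\Psi=1$ and $\Psi(-s,y)^*\Psi(s,y)=1$, so $F\in su(n)$.

The vector field $W=\partial_s+2s\partial_X$ annihilates $v$. For compactly supported $h$ we have $sGh=G(sh)+\frac i{2\pi}\iint h$. So (\ref{int}) yields $W\Psi=2iF_X+G(vW\Psi)$, and therefore $W\Psi=2i\Psi F_X$. At $s=0$ this gives $\tr\omega^2=4|F_X|^2$ for all $y$.

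Let $g_\pm\in L^2_\pm\cap H^1$ be the values of $\tr\omega^2$ for large $\pm y$. Then $\mathrm{p.v.}\int g_\pm\,ds/s=\pm\pi i\,g_\pm(0)$. Since $v_X=-v_s/2s$, Lemma \ref{Lvar} and (\ref{om}) give
\[
\frac{\tau_X}\tau=-\frac1{2\pi i}\int\frac{g_+(s)-g_-(s)}{4s}\,ds=-|F_X|^2 .
\]
If $u_0$ is replaced by $\epsilon u_0$, then $\tau$, $F$ and their $X$-derivatives are real-analytic in $\epsilon\in\R$, by Step 1. This removes the smallness assumption. Density and (\ref{vb}) remove the assumption $u_0\in C_c^\infty$.

\emph{Step 4: the limits.} By (\ref{vb}) and the Lipschitz bound for $\cD$, we may assume $u_0\in C_c^\infty$. Then $v=0$ for $X\ll0$. For $X\gg0$ substitute $s=\sqrt X+x/(2\sqrt X)$, which does not change $\cD$. The potential becomes
\[
u_0(-x-x^2/4X,y)=u_0(-x,y)+u_0(x+4X,y)+o(1)\qquad\text{in }L^1_yH^1_x .
\]
Multiply it by a small real $\epsilon$, and let $\Psi_1,\Psi_2$ be the eigenfunctions of $\epsilon u_0(-x,y)$ and $\epsilon u_0$. Then $\Psi_1(x,y)+\Psi_2(x+4X,y)-1$ solves (\ref{int}) up to $o(1)$ in $C_b(\R;H^1)$, so it differs from the eigenfunction by $o(1)$. Hence the integral in Lemma \ref{Lvar} splits in the limit into the contributions of the two summands. Integrating in $\epsilon$ and using (\ref{refl}), we find
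\[
\cD(\epsilon v,0)\longrightarrow\cD(\epsilon u_0,0)\,\overline{\cD(\bar\epsilon u_0,0)}\qquad(X\to+\infty)
\]
for small real $\epsilon$. The left side is entire in $\epsilon$ and locally bounded, uniformly in $X$. By Vitali's theorem the convergence holds at $\epsilon=1$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T1}]
By (\ref{rad}), $|D|\le1$ on $\R$, and hence on $\C^+$. The canonical factorization has no factor $e^{ic\la}$ with $c>0$, because $D(i\beta)\to1$. So (\ref{canon}) holds.

For $\la=i\beta\to i\infty$ we have $\Psi_0\to1$ uniformly and $\la\cA_\la\to-1$ strongly on $L^2$. By (d), $\la\,\partial_x\Psi_0\to-u_0$ in $L^2$, so $\beta^2\kappa(i\beta)\to\|u_0\|_2^2$. Integrating Lemma \ref{Lkappa} from $i\beta$ to $i\infty$ gives $-4\pi\beta\log|D(i\beta)|\to\|u_0\|_2^2$. Now multiply (\ref{canon}) by $-4\pi\beta$ and let $\beta\to\infty$. The integral converges monotonically. The sum converges by domination, since $Z$ is bounded and satisfies the Blaschke condition. This gives (\ref{trace}).
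\end{proof}

\section{Inverse problem: A $\db$-problem with a reality condition}\label{S4}

Write $\db=\partial_{\bar\la}$ and $\cC h(\la)=\frac1\pi\int h(\zeta)(\la-\zeta)^{-1}dA(\zeta)$. For $h\in L^1\cap L^\infty$ we have $\db\cC h=h$, $\cC h\in C_0$, and
\begin{equation}\label{cb}
\|\cC h\|_\infty\le C\|h\|_1^{1/2}\|h\|_\infty^{1/2}.
\end{equation}

\begin{lemma}\label{Ldbar}
Let $a\in L^1\cap C_0(\C;su(n))$ satisfy $a(\bar\la)=a(\la)$. Then $\db f=af$ has a unique solution $f\in1+C_0$. It depends real-analytically on $a$, and
\[
\det f=1,\qquad f(\bar\la)^*f(\la)=1,\qquad\int af\,dA\in su(n).
\]
Every bounded solution of $\db g=ag$ is $fA$ with $A$ constant. For $h\in L^1\cap L^\infty$, the only solution of $\db g=ag+h$ in $C_0$ is $f\,\cC(f^{-1}h)$.
\end{lemma}

\begin{proof}
The operator $g\mapsto\cC(ag)$ is compact on $C_b$, by the Arzel\`a--Ascoli theorem for compactly supported $a$ and by (\ref{cb}) in general. Suppose $g=\cC(ag)$. Since $a(\bar\la)^*=-a(\la)$, the function $g(\bar\la)^*g(\la)$ is entire. It tends to $0$, so $g=0$ on $\R$. On any small disc the Neumann series gives an invertible solution $f_1$, and $f_1^{-1}g$ is holomorphic there. So the zeros of $g$ are isolated unless $g\equiv0$, and we conclude that $g\equiv0$.

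The Fredholm alternative now gives $f$ and its analytic dependence on $a$. The remaining identities follow from Liouville's theorem. For compactly supported $a$, $\frac1\pi\int af\,dA$ is the coefficient of $\la^{-1}$ in $f$, so it lies in $su(n)$. The general case follows by density.
\end{proof}

\begin{lemma}\label{Lcurv}
Assume in addition that $a\in C_c^\infty$. Then, for $\la\in\C^+$,
\begin{equation}\label{curv}
|f(\la)|\le\sqrt n\,\exp\int_{\C^+}\Gamma(\la,\zeta)\,d\nu(\zeta),\qquad\Gamma(\la,\zeta)=\log\Big|\frac{\la-\bar\zeta}{\la-\zeta}\Big|,
\end{equation}
where $d\nu=\pi^{-1}|\partial_\beta a|\,dA$.
\end{lemma}

\begin{proof}
Let $\psi$ be a column of $f$; it has no zeros. The connection $\nabla_1=\partial_\alpha-2a$, $\nabla_2=\partial_\beta$ is unitary, and $(\nabla_1+i\nabla_2)\psi=0$. Applying $\nabla_1-i\nabla_2$ gives $(\nabla_1^2+\nabla_2^2)\psi=-2ia_\beta\psi$. Therefore
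\[
(\partial_\alpha^2+\partial_\beta^2)\log|\psi|=\frac{\re\langle-2ia_\beta\psi,\psi\rangle}{|\psi|^2}+2\,\frac{|\nabla_1\psi|^2|\psi|^2-|\langle\nabla_1\psi,\psi\rangle|^2}{|\psi|^4}\ge-2|a_\beta| .
\]
So $\log|\psi|-\int\Gamma d\nu$ is subharmonic in $\C^+$. It vanishes on $\R\cup\{\infty\}$, where $f$ is unitary, and the maximum principle applies.
\end{proof}

\section{The Cauchy problem I: Existence and uniqueness}\label{S5}

The reflection $(x,y,t)\mapsto(-x,-y,-t)$ preserves (\ref{ward}), (\ref{formula}), the determinant $D$, and the construction of Section \ref{S6}. So from now on we give the proofs for $t\ge0$.

For a function $h$ on $\R^2$ put $\tilde h=h(x',y')$, where $x'=x-t|\la|^2$ and $y'=y+2t\alpha$. Thus $a=t\tilde u_0$, and
\begin{equation}\label{chain}
\db\tilde h=t\cL\tilde h,\qquad\cM\tilde h=\bar\la\cL\tilde h .
\end{equation}
On $\C^+$ the map $\la\mapsto(x',y')$ is injective, with $dx'dy'=4t^2\beta\,dA$. Hence
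\[
I_h(x,y,t):=t\int_\C|\tilde h|\,dA=\iint|h(x',y')|\,\big(4t(x-x')-(y-y')^2\big)_+^{-1/2}dx'dy' .
\]
Let $h\in W^{2,1}$. Integrating first in $y'$, $x'$ or $y$, and using (\ref{sob}), we obtain
\begin{equation}\label{I}
I_h\le C(1+t)^{-1/2}\|h\|_{W^{2,1}},\qquad\int I_h\,dy\le\pi\|h\|_1 .
\end{equation}
Moreover $I_h\to0$ as $|x|+|y|\to\infty$, locally uniformly in $t>0$. By density it suffices to check this for $h\in C_c^\infty$. Then $\tilde h$ is supported in the intersection of a vertical strip of bounded width with an annulus of bounded area. When this intersection is nonempty the radius of the annulus tends to infinity, so its area tends to $0$.

\begin{proof}[Proof of Theorem \ref{T2}]
Define $f$ and $Q$ by (\ref{formula}) and Lemma \ref{Ldbar}.

\emph{Step 1: continuity and bounds.} Put $s=\sqrt t$, $\zeta=s\la$, and $h^\flat(\zeta)=h(x-|\zeta|^2,y+2s\re\zeta)$. Then (\ref{formula}) becomes
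\[
\partial_{\bar\zeta}f=s\,u_0^\flat f,\qquad Q=\frac1\pi\int u_0^\flat f\,dA(\zeta).
\]
By (\ref{sob}) and density, $h^\flat\in L^1\cap C_0$ depends continuously on $(h,x,y,s)\in W^{2,1}\times\R^3$. So $f$ and $Q$ have $k-3$ derivatives in $(x,y)$, all jointly continuous in $(Q_0,x,y,s)$. At $s=0$ we get $f=1$ and $Q=\int_0^\infty u_0(x-r,y)\,dr=Q_0$. For Schwartz data $Q$ is a smooth even function of $s$, and hence a smooth function of $t\ge0$.

By (\ref{cb}), the norm of $g\mapsto\cC(ag)$ on $C_b$ is at most $C(tI_{u_0})^{1/2}$. On $0<t\le t_0$ this is small outside a compact subset of $\R^2\times(0,t_0]$. So $f^{\pm1}$ is bounded for $t\le t_0$, and $f\to1$ uniformly in $\la$ as $|x|+|y|\to\infty$. For a derivative $\partial^\gamma$ in $(x,y)$ with $\gamma\ne0$, Lemma \ref{Ldbar} gives
\begin{equation}\label{df}
\partial^\gamma f=f\,\cC\Big(f^{-1}\sum_{\delta<\gamma}\binom\gamma\delta\partial^{\gamma-\delta}a\;\partial^\delta f\Big).
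\end{equation}
By induction these derivatives are bounded for $t\le t_0$, and
\begin{equation}\label{dQ}
|\partial^\gamma Q|\le C(t_0)\sum_{\delta\le\gamma}I_{\partial^\delta u_0},\qquad|\gamma|\le k-3 .
\end{equation}

\emph{Step 2: the equation.} Assume first that $Q_0\in C_c^\infty$ and $t>0$. Then $f$ is smooth, and $f=1+Q/\la+f_2/\la^2+\cdots$ for large $|\la|$. By (\ref{chain}), the operators $\cL-\tilde u_0$ and $\cM-\bar\la\tilde u_0$ commute with $\db-a$. Applied to $f$, they give solutions of $\db g=ag$ with limits $-Q_x$ and $-Q_y$ at infinity. Therefore
\begin{equation}\label{laxf}
\cL f=\tilde u_0f-fQ_x,\qquad\cM f=\bar\la\tilde u_0f-fQ_y .
\end{equation}
The coefficients of $\la^{-1}$ give $\partial_xf_2=Q_y+QQ_x$ and $\partial_yf_2=Q_t+QQ_y$. Eliminating $f_2$ yields (\ref{ward}).

Put $r_0=\partial_y^2Q_0+[\partial_yQ_0,u_0]$ and $b=\bar\la\tilde u_0-\widetilde{\partial_yQ_0}$. By (\ref{chain}), $a_t=\db b-[a,b]+t\tilde r_0$. Also $f_t=f\,\cC(f^{-1}a_tf)$, so $Q_t=\frac1\pi\int f^{-1}a_tf\,dA$. Since $f^{-1}(\db b-[a,b])f=\db(f^{-1}bf)$ has integral zero,
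\begin{equation}\label{Qt}
Q_t=\frac t\pi\int f^{-1}\tilde r_0f\,dA(\la)=\frac1\pi\int f^{-1}r_0^\flat f\,dA(\zeta).
\end{equation}
For general $Q_0\in W^{k,1}$ we have $r_0\in W^{k-2,1}$. By Step 1 and approximation, (\ref{ward}), (\ref{Qt}) and the first identity in (\ref{laxf}) remain true. Together with (\ref{dQ}), this gives the stated continuity, boundedness and spatial decay of the derivatives (\ref{ders}).

\emph{Step 3: energy.} Equation (\ref{ward}) implies
\begin{equation}\label{en}
\partial_t|Q_x|^2=2\partial_y\langle Q_x,Q_y\rangle-\partial_x|Q_y|^2 .
\end{equation}
Integrate over $[-X,X]\times\R\times[0,t_0]$. There is no flux at $y=\pm\infty$. By (\ref{I}) and (\ref{dQ}), $\int|Q_y(\pm X,y,t)|^2dy\le C\sup_y|Q_y(\pm X,y,t)|$, which tends to $0$ boundedly as $X\to\infty$. So the energy is constant.

\emph{Step 4: uniqueness.} Let $Q$ now be any global solution with datum $Q_0$. The vector field $V=\cM-\bar\la\cL=\partial_t-2\alpha\partial_y+|\la|^2\partial_x$ is real. Put $A=Q_y-\bar\la Q_x$, and let $g$ solve the transport equation $Vg=Ag$ with $g=1$ at $t=0$. By (\ref{ward}), $V-A$ commutes with $\cL-Q_x$. Since $V\tilde u_0=0$, it follows that $(\cL-Q_x)g=-g\tilde u_0$. Differentiating $Vg=Ag$ in $\bar\la$ then gives $(V-A)\db g=-g\tilde u_0$, so $\db g=-tg\tilde u_0$. Thus $\db(g^{-1})=ag^{-1}$.

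For large $|\la|$ write $g=(1-Q/\la)g_1$. Then $Vg_1=A_1g_1$, where
\[
A_1=(1-Q/\la)^{-1}\Big(\frac{Q_t-Q_yQ}\la-\frac{\bar\la}\la(Q_y-Q_xQ)\Big).
\]
Follow the integral line of $V$ through a fixed point $(x,y,t)$. At each earlier time its position tends to spatial infinity as $\la\to\infty$, so $A_1\to0$ boundedly along it, by Definition \ref{Dsol}. Hence $g\to1$, and $g^{-1}=f$. Now $A=(Vg)g^{-1}$ is determined by $Q_0$ for all $\la$. This determines $Q_x$, and therefore $Q$.

\emph{Step 5: decay.} For $\la\in\C^+\setminus Z$ define
\begin{equation}\label{Psi}
\Psi(x,y,t,\la)=f(\la)^{-1}\Psi_0(x',y',\la).
\end{equation}
By (\ref{chain}), the second factor solves $\db g=ag$. So $\Psi$ is holomorphic in $\la$. Also $\det\Psi=1$, and $\cL\Psi=Q_x\Psi$ by (\ref{laxf}).

Suppose that $\Psi_0$ is bounded. Since $f$ is unitary on $\R$, the maximum principle gives $|\Psi|\le\sup|\Psi_0|$. So $f^{\pm1}$ is bounded uniformly in $t$. For $h\in W^{2,1}$ and $t\ge1$, (\ref{sob}) and (\ref{I}) show that $t\tilde h$ is $O(1)$ in $L^1_\alpha L^\infty_\beta$ and $O(t^{-1/2})$ in $L^1$. Hence it is $O(t^{-1/4})$ in $L^1_\alpha L^2_\beta$. By Plancherel's theorem in $\beta$, $\cC$ maps $L^1_\alpha L^2_\beta$ to $L^\infty_\alpha L^2_\beta$. Induction in (\ref{df}) now shows that $\partial^\gamma f=O(t^{-1/4})$ in $L^\infty_\alpha L^2_\beta$ for $\gamma\ne0$. The same holds for $f^{-1}(\la)=f(\bar\la)^*$. On differentiating (\ref{formula}) and (\ref{Qt}), every term is $O(t^{-1/2})$.
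\end{proof}

\begin{remark}\label{jump}
By (\ref{Qt}), $Q_t(x,y,0^+)=\int_{-\infty}^xr_0\,dx'$ and $Q_t(x,y,0^-)=-\int_x^\infty r_0\,dx'$. So the global solution is not $C^1$ across $t=0$ unless $\int_\R r_0\,dx\equiv0$. The smoothness stated in \cite{Wu1}, \cite{Wu2} should be understood on either side of the initial plane.
\end{remark}

\section{The Cauchy problem II: Solitons}\label{S6}

Fix $j$, and put $m=m_j$ and $w=(\la-\la_j)/(\la-\bar\la_j)$. Let $\Delta_j\subset\C^+$ be a closed disc centered at $\la_j$ that contains no other point of $Z$. Let $\mathcal B_j$ be the compact set of rational functions
\[
B=w^{-m}\Theta,\qquad\Theta=\prod_{l=1}^{mn}(1-\Pi_l+w\Pi_l),
\]
where the $\Pi_l$ are orthogonal projections of rank one. Each such $B$ satisfies $\det B=1$ and $B(\bar\la)^*B(\la)=1$, and
\begin{equation}\label{BS}
B=1-S/\la+O(\la^{-2}),\qquad S=2i\im\la_j\Big(\sum_l\Pi_l-m\Big)\in su(n).
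\end{equation}
The factorization below is that of Uhlenbeck \cite{U}. It was used to split off solitons in \cite{DT} and \cite{Wu2}.

\begin{lemma}\label{Lfac}
\emph{(i)} Suppose $w^mN$ is holomorphic near $\la_j$ and $\det N=1$. There is a unique $B\in\mathcal B_j$ such that $NB^{-1}$ is holomorphic at $\la_j$. If $N$ depends real-analytically on parameters, so does $B$.

\emph{(ii)} Suppose $B_k\in\mathcal B_j$, $\det N_k=1$, and $N_kB_k^{-1}$ is holomorphic on $\Delta_j$. If $N_k$ converges uniformly on $\partial\Delta_j$ to a function holomorphic on $\Delta_j$, then $B_k\to1$.
\end{lemma}

\begin{proof}
(i) Put $\Phi=w^mN$, so that $\det\Phi=w^{mn}$. If $\Pi$ projects onto a null vector of $\Phi(\la_j)$, then $\Phi(1-\Pi+w^{-1}\Pi)$ is holomorphic. Repeating this $mn$ times produces $B$. The quotient of two choices is holomorphic and invertible at $\la_j$, and by the reality condition also at $\bar\la_j$. So it equals $1$.

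Let $\mathcal K$ be the Hardy space of row vectors on $|w|<1$. The subspace $\mathcal K\Theta$ has codimension $mn$. It is defined by the condition $g\,\mathrm{adj}\,\Phi=O(w^{mn})$, a linear system of constant rank in the first $mn$ Taylor coefficients of $g$. So its orthogonal complement locally has an orthonormal basis of polynomials $e_l$ that is real-analytic in the parameters. The reproducing kernel of this complement is $(1-\Theta(w')^*\Theta(w))/(1-\bar w'w)$. Taking $w'=1$ gives $\Theta(w)=1-(1-w)\sum_le_l(1)^*e_l(w)$.

(ii) Let $B$ be a limit point of $B_k$. By the maximum principle, $(\lim N_k)B^{-1}$ extends holomorphically to the disc, with determinant $1$. So $B^{\pm1}$ is holomorphic at $\la_j$, and $B=1$ as in (i).
\end{proof}

We apply this to the function $\Psi$ of (\ref{Psi}). Near any point of $\R^2$ the equation $\cL H=u_0H$ has a solution with $\det H=1$ that is holomorphic in $\la\in\Delta_j$. To obtain it, cut $u_0$ off to a small disc and sum the Neumann series for (\ref{int}) in $C_b$. Then $H^{-1}\Psi_0$ is annihilated by $\cL$ and $\db$. So it equals $N(x+\la y,\la)$, where $w^mN(z,\la)$ is holomorphic in both variables. Since $x'+\la y'=x+\la y+\la^2t$, locally in $(x,y,t)\in\R^3$ and near $\la_j$ we have
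\[
\Psi=\big(f^{-1}H(x',y',\la)\big)\,N(x+\la y+\la^2t,\la).
\]
The first factor is holomorphic in $\la$ and has determinant $1$. By Lemma \ref{Lfac}(i) there is a unique $B_j(x,y,t,\cdot)\in\mathcal B_j$ such that
\[
\chi_j=\Psi B_j^{-1}\quad\text{is holomorphic on }\Delta_j ,
\]
and $B_j$ is real-analytic on $\R^3$. Define $S_j$ from $B_j$ by (\ref{BS}). Clearly $|S_j|\le C_nm_j\im\la_j$.

\begin{lemma}\label{Lsol}
$S_j$ is a soliton with pole $\la_j$, and $\|\partial_xS_j(t)\|_2^2=8\pi m_j\im\la_j$.
\end{lemma}

\begin{proof}
We drop the index $j$ from $B,S,\chi,\Delta$. Both $\cL$ and $\cM$ annihilate $N(x+\la y+\la^2t,\la)$. So $(\cL B)B^{-1}$ and $(\cM B)B^{-1}$ are holomorphic at $\la_j$, and by the reality condition at $\bar\la_j$. They therefore equal their values $S_x$ and $S_y$ at infinity. Thus $B$ solves (\ref{lax}) for $S$, and $S$ solves (\ref{ward}). For fixed $t$, $\Psi\to1$ on $\partial\Delta$ as $|x|+|y|\to\infty$. So $S\to0$ by Lemma \ref{Lfac}(ii).

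Put $\omega_B=B_xB^{-1}$. It is rational in $\la$, with $\omega_B(\bar\la)^*=-\omega_B(\la)$ and $\la\omega_B\to-S_x$ at infinity. Hence
\begin{equation}\label{res}
S_x=\varrho^*-\varrho,\qquad\varrho=\frac1{2\pi i}\oint_{\partial\Delta}\omega_B\,d\la .
\end{equation}
From $\Psi=\chi B$ we obtain
\begin{equation}\label{split}
B\Psi^{-1}\Psi_xB^{-1}=\chi^{-1}\chi_x+\omega_B .
\end{equation}
By (d), $\nabla\Psi$ is bounded in $L^2$ for $\la\in\partial\Delta$ and bounded $t$. By (\ref{res}) and (\ref{split}), so is $S_x$. By (d) again, so is $\nabla B$, and therefore so are the gradients of all partial fraction coefficients of $B$. In particular $S_y\in L^2$, and (\ref{en}) shows that the energy of $S$ is constant.

For bounded $\phi$ with $\nabla\phi\in L^2$, integrating the first identity of (\ref{om}) by parts gives
\begin{equation}\label{star}
\iint\tr\big((\cL\phi-[S_x,\phi])\,\omega_B\big)=\iint\tr(\phi_xS_x).
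\end{equation}
(A cutoff at radius $r$ has gradient bounded in $L^2$ and supported where $|x|+|y|\ge r$, so it contributes nothing as $r\to\infty$.)

Now take $t=0$. By Cauchy's formula, $\chi$ is holomorphic inside $\Delta$ with values in the space of such $\phi$. We have $\cL\chi=Q_x\chi-\chi S_x$. Differentiating in $\la$ shows that $\phi=\chi^{-1}\chi_\la$ satisfies $\cL\phi-[S_x,\phi]=\chi^{-1}\chi_x$. Put $\kappa_B=\iint\tr\omega_B^2$. Then (\ref{split}) and (\ref{star}) give
\[
\kappa-\kappa_B=\iint\tr(\chi^{-1}\chi_x)^2+2\iint\tr(\phi_xS_x),
\]
which is holomorphic at $\la_j$. By Lemma \ref{Lkappa}, the principal part of $\kappa_B$ at $\la_j$ is $4\pi im/(\la-\la_j)$. The function $\kappa_B$ is rational, vanishes at infinity, and satisfies $\kappa_B(\bar\la)=\overline{\kappa_B(\la)}$. Therefore
\[
\kappa_B(\la)=-\frac{8\pi m\im\la_j}{(\la-\la_j)(\la-\bar\la_j)} .
\]
Since $\la^2\kappa_B\to\iint\tr S_x^2=-\|S_x\|_2^2$, the lemma follows.
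\end{proof}

\section{The Cauchy problem III: Uniform asymptotics}\label{S7}

The map $\mathbf v(\la)=(|\la|^2,-2\re\la)$ is a homeomorphism of $\overline{\C^+}$ onto the closed region bounded by a parabola. Consider a sequence $(x_k,y_k,t_k)$ with $t_k\to\infty$. We say that it has \emph{direction} $\mu\in\overline{\C^+}$ if $(x_k,y_k)/t_k\to\mathbf v(\mu)$, and direction $\infty$ if $(x_k,y_k)/t_k$ has no limit point in that region. Every sequence has a subsequence with a direction. Put $(B_\mu,S_\mu)=(B_j,S_j)$ if $\mu=\la_j$, and $(B_\mu,S_\mu)=(1,0)$ if $\mu\notin Z$.

\begin{lemma}\label{Llim}
Along a sequence with direction $\mu$, we have $Q-S_\mu\to0$, and $B_j\to1$ whenever $\la_j\ne\mu$. Moreover $\Psi B_\mu^{-1}\to1$ locally uniformly in $\C^+\setminus(Z\setminus\{\mu\})$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. We suppress the index $k$. The measure $\nu$ of Lemma \ref{Lcurv} is
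\[
d\nu=\frac2\pi t^2\beta\,|\widetilde{\partial_xu_0}|\,dA=\frac1{2\pi}|\partial_xu_0(x',y')|\,dx'dy' .
\]
Its mass is bounded independently of $(x,y,t)$. If $Q_0$ is approximated in $W^{5,1}$ by test functions, the densities converge in $L^1$ and locally uniformly. So (\ref{curv}) holds for our data.

For $\la\in\C^+$ outside any neighborhood of $\mu$, the point $(x',y')=(x,y)-t\mathbf v(\la)$ tends to infinity uniformly. Hence the mass of $\nu$ outside that neighborhood tends to $0$, and
\begin{equation}\label{one}
\Psi_0(x',y',\la)\to1\quad\text{locally uniformly in }\C^+\setminus(Z\cup\{\mu\}).
\end{equation}

\emph{Step 1: bounds away from $\mu$.} Let $O$ be an open neighborhood of $\{\mu,\bar\mu\}$ in the Riemann sphere, symmetric about $\R$, and let $O'\Subset O$ be a small neighborhood of $\mu$. Let $\nu'$ be the part of $\nu$ outside $O'$, and let $\epsilon\to0$ be its mass. We have
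\[
e^{\Gamma(\la,\zeta)}\le1+2\min(\im\la,\im\zeta)/|\la-\zeta| .
\]
So $|f(\la)|\le C\exp\int\Gamma d\nu'$ for $\la\in\C^+\setminus O$. The density of $\nu$ is at most $Ct^2\im\zeta$, so the disc $|\zeta-\la|<(t(1+\beta))^{-2}$ contributes $O(1)$ to the integral. Outside this disc, $\Gamma\le C+3\log(t(1+\beta))$. Using $\det f=1$ and the reality condition, we get
\begin{equation}\label{fb}
|f^{\pm1}(\la)|\le C\big(t(1+|\beta|)\big)^{3n\epsilon},\qquad\la\in\C\setminus O .
\end{equation}
Also, once $n\epsilon\le1$, Jensen's inequality gives $\exp(n\int\Gamma d\nu')\le1+n\int e^\Gamma d\nu'$. So $f$ is bounded in $L^1_{loc}(\C\setminus O)$.

\emph{Step 2: the limit of $f$.} Suppose first that $\mu=\infty$, and take $O=\{|\la|>R\}$. In $O\cap\C^+$ the function $\Psi_0$ is uniformly bounded, and $\Psi$ is bounded and holomorphic. At the boundary $|\Psi|\le Ct^{o(1)}$, by (\ref{fb}) on the arc and by unitarity of $f$ on $\R$. The maximum principle gives $|f|\le Ct^{o(1)}$ on all of $\C$. By (\ref{I}), $\|af\|_1\to0$. So $Q\to0$ and $f=1+\cC(af)\to1$ in $L^1_{loc}$. In this case put $\Phi=1$.

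Now let $\mu$ be finite and $O$ small. We have $\int|a|\,dA\le Ct^{-1/2}$ and $\int|a||\beta|\,dA\le\|u_0\|_1/2t$. So (\ref{fb}) gives $\int_{\C\setminus O}|af|\,dA\to0$. Thus $f$ differs from $1+\cC(1_Oaf)$ by a term tending to $0$ in $L^1_{loc}$. The functions $1+\cC(1_Oaf)$ are holomorphic in the exterior of $O$, including $\infty$. By Step 1 they form a normal family there, and their coefficient of $\la^{-1}$ is $Q+o(1)$.

Shrink $O$ and pass to a diagonal subsequence. We obtain a function $\Phi$, holomorphic on the sphere minus $\{\mu,\bar\mu\}$, such that $f^{\pm1}\to\Phi^{\pm1}$ almost everywhere and in $L^1_{loc}(\C\setminus\{\mu,\bar\mu\})$. It satisfies
\[
\det\Phi=1,\qquad\Phi(\bar\la)^*\Phi(\la)=1,\qquad\Phi=1+\la^{-1}\lim Q+O(\la^{-2}).
\]
If $\mu$ is real, then $\Gamma(\cdot,\mu)=0$, so $\int\Gamma d\nu\to0$ in $L^1_{loc}(\C^+)$. By (\ref{curv}), $\Phi$ is bounded in $\C^+$, and hence in $\C^-$. So the singularity at $\mu$ is removable and $\Phi=1$.

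\emph{Step 3: identification.} In all cases, (\ref{Psi}) and (\ref{one}) show that $\Psi\to\Phi^{-1}$ in $L^1_{loc}$, hence locally uniformly, in $\C^+\setminus(Z\cup\{\mu\})$. If $\la_j\ne\mu$, Lemma \ref{Lfac}(ii) on a disc not containing $\mu$ gives $B_j\to1$.

If $\mu\in\C^+$, we may assume that $B_\mu$ converges to some $B$. The functions $\Psi B_\mu^{-1}$ are holomorphic near $\mu$ and have determinant $1$. They converge on a small circle about $\mu$, and therefore inside it. So $(B\Phi)^{\pm1}$ is holomorphic at $\mu$, and by the reality condition at $\bar\mu$. Hence $B\Phi=1$. Comparing coefficients of $\la^{-1}$ gives $\lim Q=\lim S_\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We have $\sum\sup|S_j|<\infty$. By Lemma \ref{Llim} and dominated convergence, $Q-\sum S_j\to0$ along every sequence with a direction. This is the uniform convergence. With Theorem \ref{T2}, it shows that $Q$ is bounded.

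Suppose $\la\in Z$. By (b), there is a nonzero $\psi_0\in L^4$ with $\cL\psi_0=u_0\psi_0$. Then $\psi=f^{-1}\tilde\psi_0\in L^4(dxdy)$ solves $\cL\psi=Q_x\psi$, so $\psi=G(Q_x\psi)$. Hence
\[
\psi_x=\cA_\la(Q_x\psi),\qquad\psi=\cA_\la(Q\psi)-G(Q\psi_x).
\]
The first identity gives $\|\psi_x\|_{4/3}\le C\|u_0\|_2\|\psi\|_4$. The second then gives
\[
\|\psi\|_4\le C\|Q(t)\|_\infty(1+\|u_0\|_2)\|\psi\|_4 ,
\]
with $C$ depending only on $\la$ (compare the estimates of \cite{NRT}). This bounds $\|Q(t)\|_\infty$ from below.
\end{proof}

\section{The Cauchy problem IV: Asymptotics in the energy norm}\label{S8}

Let $\theta_j$ be a smooth cutoff function of $(x,y)/t$, equal to $1$ near $\mathbf v(\la_j)$ and supported in $\mathbf v(\Delta_j)$. The $L^2(dxdy)$ norm of its spatial gradient is independent of $t$.

\begin{lemma}\label{Lorth}
As $t\to\infty$,
\[
\|(1-\theta_j)\partial_xS_j\|_2\to0,\qquad\langle Q_x-\partial_xS_j,\partial_xS_j\rangle_{L^2}\to0 .
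\]
\end{lemma}

\begin{proof}
We again drop the index $j$. Error terms are uniform in $\la\in\partial\Delta$, and for functions they are measured in $L^2(dxdy)$. By (d) and Lemma \ref{Lsol}, $\omega_B$ is bounded in $L^2$ uniformly in $t$. By Lemma \ref{Llim}, $B\to1$ uniformly on the support of $1-\theta$, and $\chi\to1$ uniformly on the support of $\theta$.

First take $\phi=(1-\theta)(B-1)$. Then $\cL\phi=(1-\theta)S_x+o(1)$ and $\phi_x=(1-\theta)\omega_B+o(1)$. By (d),
\[
(1-\theta)\omega_B=\cA_\la\big((1-\theta)S_x\big)+o(1).
\]
The main term on the right is holomorphic in $\Delta$. Integrating over $\partial\Delta$ gives $(1-\theta)\varrho=o(1)$, and (\ref{res}) proves the first claim.

Next take $\phi=\theta(\chi-1)$ and put $r=\theta(Q_x-S_x)$. Since $\cL\chi=Q_x\chi-\chi S_x$, we have $\cL\phi-[S_x,\phi]=r+o(1)$. By (\ref{star}),
\[
\iint\tr(r\omega_B)=\iint\tr(\phi_xS_x)+o(1).
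\]
Again the main term on the right is holomorphic in $\Delta$, so $\iint\tr(r\varrho)\to0$. By (\ref{res}), $\langle r,S_x\rangle=2\re\iint\tr(r\varrho)$. With the first claim, this proves the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Put $x=X+tp^2$ and $y=-2tp$. In (\ref{formula}) substitute $\la=p+y'/2t-is/\sqrt t$. With the potential (\ref{v}), the problem becomes
\[
\Big(\partial_{y'}-\frac i{2\sqrt t}\,\partial_s\Big)f=v_{X,p,t}\,f,\qquad\sqrt t\,Q=\frac1{2\pi}\iint v_{X,p,t}\,f\,dsdy' .
\]
This is the direct problem for $v_{X,p,t}$ at the spectral parameter $i/(2\sqrt t)$. Let $(X,p)$ range over a compact set. By Lemma \ref{Ldet}, the determinant tends to $\tau(X,p)\ne0$ as $t\to\infty$. So for large $t$ we have $f=\Psi[v_{X,p,t},i/(2\sqrt t)]$, by (b) and (c). Lemma \ref{Ldet}(ii) now gives
\[
\sqrt t\,Q(X+tp^2,-2tp,t)\to F(X,p)\quad\text{locally uniformly.}
\]

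The operator $\mathcal J_th(X,p)=\sqrt{2t}\,h(X+tp^2,-2tp)$ is unitary on $L^2(\R^2)$. Since the energy is constant, $\mathcal J_tQ_x(t)\to\sqrt2F_X$ weakly in $L^2$.

After a Fourier transform in $x$, $U(t)$ is a Schr\"odinger group in $y$. Its explicit kernel shows that the Fourier transform in $X$ of $\mathcal J_tU(t)h$ is
\[
e^{\frac{i\pi}4\operatorname{sgn}\xi}\sqrt{\frac{|\xi|}{2\pi}}\int e^{-i\xi py}\,e^{-i\xi y^2/4t}\,\widehat h(\xi,y)\,dy .
\]
So $\mathcal J_tU(t)$ converges strongly to a unitary operator $\mathcal W$. Therefore $U(-t)Q_x(t)$ converges weakly to $u_+=\mathcal W^{-1}(\sqrt2F_X)$. By (\ref{rad}), $\|u_+\|_2^2=-4\int\log|D|$.

Choose the discs $\Delta_j$, $j\le N$, disjoint. On the support of $\theta_j$ we have $X\ge ct$ with $c>0$, so $\theta_jU(t)u_+\to0$ in $L^2$. By Lemma \ref{Lorth}, the functions $\partial_xS_j$, $j\le N$, and $U(t)u_+$ are asymptotically orthogonal. The inner product of each of them with $Q_x$ tends to its squared norm. The limit in the theorem therefore equals
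\[
\|u_0\|_2^2-8\pi\sum_{j\le N}m_j\im\la_j+4\int_\R\log|D(p)|\,dp ,
\]
and (\ref{trace}) completes the proof.
\end{proof}

We finish with examples. If $D$ has no real zero, then $Z$ is finite and $\sigma=0$, so the remainder in Theorem \ref{T4} tends to $0$. The next lemma produces data of the opposite kind.

\begin{lemma}\label{Lex}
Let $n\ge2$, and let $d$ be a bounded holomorphic function in $\C^+$ such that $d-1$ is a Schwartz function on $\R$. Then there is a Schwartz datum $Q_0$ with $|D|\le C|d|$ in $\C^+$.
\end{lemma}

\begin{proof}
We may take $n=2$ and $d\not\equiv1$. Write $q=1-d=\int_0^\infty e^{i\la s}K(s)\,ds$, where $K$ is Schwartz and vanishes for $s<0$. Put $A_+=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $A_-=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. Let $\varphi_\pm\in L^2_\pm$ be scalar functions with bounded, rapidly decreasing Fourier transforms. Let $v_\pm$ be the purely imaginary functions with
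\[
\widehat v_\pm(\xi,y)=\xi\,\widehat\varphi_\pm(\xi)K(-\xi y)\quad\text{for }\pm\xi>0,\qquad\text{and put }u=v_+A_++v_-A_- .
\]
Then $\|u(\cdot,y)\|_{H^1}\le C(1+|y|)^{-3/2}$, so $u\in\U$. The function $v_\pm$ is supported in $\mp y\ge0$, and $(Gv_\pm)(x,0)=q(\la)\varphi_\pm(x)$.

Let $c\in\C$ and $\la\in\C^+$. On the half-plane $\mp y>0$, the solutions in $\Y$ of $\cL\psi=cu\psi$ are $\exp(c\,Gv_\pm A_\pm)h_\mp(x+\la y)$ with $h_\mp\in L^2_\mp$. So $\cD(cu,\la)=0$ if and only if
\begin{equation}\label{exc}
e^{z\varphi_-A_-}h_+=e^{z\varphi_+A_+}h_-,\qquad z=cq(\la),
\end{equation}
has a nonzero solution $h_\pm\in L^2_\pm$.

We arrange that this happens for $z=1$. Take a smooth loop $\gamma$ on $\R\cup\{\infty\}$ which winds once around $0$, once around $-2$, and zero times around $-1$. Splitting logarithms into positive and negative frequencies, write
\[
\gamma=c_0\frac{x-i}{x+i}\,e^{a_++a_-},\qquad\gamma+1=c_1e^{2\varphi_++b_-},\qquad\frac{\gamma+2}\gamma=c_2e^{2\varphi_-+b_+}.
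\]
Here the $c_l$ are constants, and the functions with subscript $\pm$ lie in $L^2_\pm$ and are smooth on $\R\cup\{\infty\}$. Put $g_-=e^{-a_-}/(x-i)\in L^2_-$ and $g_+=\gamma g_-\in L^2_+$. Then $k_-=e^{-2\varphi_+}(g_++g_-)\in L^2_-$ and $k_+=e^{-2\varphi_-}(g_++2g_-)\in L^2_+$. The vectors
\[
h_+=e^{-\varphi_+}(k_+,\,g_+)^T,\qquad h_-=e^{-\varphi_-}(k_-+g_-,\,k_--g_-)^T
\]
solve (\ref{exc}) with $z=1$.

Now cut off $\widehat\varphi_\pm$ near $0$ and $\infty$, which changes $u$ arbitrarily little in $\U$. Apply Hurwitz's theorem to $c\mapsto\cD(cu,\la)$ at a point where $q(\la)\ne0$. It shows that (\ref{exc}) is still solvable for some $z_0\ne0$. Replacing $\varphi_\pm$ by $z_0\varphi_\pm$, we have $\widehat\varphi_\pm\in C_c^\infty(\R\setminus\{0\})$ and (\ref{exc}) solvable for $z=1$. Then $Q_0=\partial_x^{-1}u$ is Schwartz, and $\cD(u/q(\la),\la)=0$ whenever $q(\la)\ne0$. Where $|d|\le\frac12$, the Lipschitz bound gives $|D|\le C|1-1/q|\le C|d|$. Elsewhere $|D|\le2|d|$.
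\end{proof}

To apply the lemma, let $b(\la)=\int_0^\infty e^{i\la s}K_0(s)\,ds$ with $K_0\in C_c^\infty(0,\infty)$ and $b(0)=1$. With principal branches, take
\[
d(\la)=\big(1-b(\la)(i/\la)^i\big)\exp\big(-b(\la)\,(i/\la+(i/\la)^{1/2})\big).
\]
Then $|d(\la)|\le C|e^{-i/\la}|\exp(-(2|\la|)^{-1/2})$. So $d$ is flat at $0$, and $d-1$ is Schwartz on $\R$. By Rouch\'e's theorem the first factor has a zero near $ie^{-2\pi l}$ for every large integer $l$. Hence the datum of Lemma \ref{Lex} emits infinitely many solitons. Moreover $e^{i/\la}D$ is bounded, so $\sigma(\{0\})\ge1$. Its solution obeys Theorem \ref{T3}, while at least $4\pi$ of its energy belongs neither to the solitons nor to the radiation.

\end{document}
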